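# Large copies of spherical configurations in sets of positive density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$ and let $P\subset\mathbb R^d$ have at most $d+1$ points. We prove that $P$ lies on a sphere if and only if every measurable subset of $\mathbb R^d$ of positive upper Banach density contains congruent copies of all large dilates of $P$. This proves the density form of Graham's spherical conjecture. It also extends Bourgain's simplex theorem to the critical dimension, including triangles in the plane.

## 1. Introduction

A finite set $P$ has the *density property in $\mathbb R^d$* if every measurable $A\subset\mathbb R^d$ of positive upper Banach density contains a congruent copy of $rP$ for all sufficiently large $r$. It is *spherical* if it lies on a sphere. Simplices are non-degenerate and are identified with their vertex sets.

The best previous results known to me are these.

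- Two-point sets have the property for $d\ge2$ (Furstenberg–Katznelson–Weiss [FKW], and independently Falconer–Marstrand).
- A $k$-dimensional simplex has it for $d\ge k+1$ (Bourgain [B]).
- A product of $l$ simplices of total dimension $k$ has it for $d\ge k+l$ (Lyall–Magyar [LM]).
- A non-spherical set fails it in every dimension (Graham [G]).
- If $A$ is replaced by an arbitrarily small neighbourhood of itself, the conclusion holds for planar triangles [FKW] and for all configurations (Ziegler [Z]).

Two problems remained.

1. Does every spherical set have the property in some dimension? This density form of Graham's conjecture is posed in [LM, §1.1]. Finite field analogues were proved by Lyall–Magyar–Parshall [LMP] and Sun [S]. The form for arbitrary colourings was recently disproved [P].
2. Is Bourgain's extra dimension necessary? See [K, §1.1], and [C, Conjecture 1] for planar triangles.

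We settle both.

**Theorem 1.** *Let $d\ge2$, and let $P\subset\mathbb R^d$ be a spherical set of $m\ge 2$ points with affine dimension $k$. Then $P$ has the density property in $\mathbb R^d$ in each of these cases:*

*(a) $m\le d+1$;*

*(b) $d>\max(k,m-k)$;*

*(c) $P$ is a product of simplices, and either $d>k$ or no factor is a segment.*

Thus all triangles have the property in $\mathbb R^2$, all cyclic quadrilaterals in $\mathbb R^3$, and $k$-dimensional boxes in $\mathbb R^{k+1}$ rather than $\mathbb R^{2k}$. The dimension is optimal for simplices. We do not determine the optimal dimension in general: for example, squares in the plane are not covered.

Write $P=\{a_0,\dots,a_{m-1}\}$ and $e(t)=e^{2\pi it}$. Let $\mathcal F_R$ be the set of Borel functions bounded by $1$ and supported in the ball $B(0,R)$. Put
$$\Lambda_r(f)=\int_{SO(d)}\int_{\mathbb R^d}\prod_j f_j(x+rUa_j)\,dx\,dU .$$
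This is unchanged by translating $P$, and is continuous in $r$ for fixed $f$. Call $P$ *stable* if, for every $R$,
$$\sup_{f_j\in\mathcal F_R}|\Lambda_r(f)-\Lambda_1(f)|\to0\qquad(r\to1).$$
We prove stability in all cases of Theorem 1. For triangles we obtain a power saving.

**Theorem 2.** *For a triangle $P\subset\mathbb R^2$ and $R\ge1$, there are $c,C>0$ such that $|\Lambda_r(f)-\Lambda_{r'}(f)|\le C|r-r'|^c$ for all $f_j\in\mathcal F_R$ and $r,r'\in[1,2]$.*

**Method.** We follow the scheme used for polynomial corners by Christ–Durcik–Roos [CDR] and Chen–Guo [CG]. One proves a smoothing inequality by reducing to functions that are locally plane waves, and then estimates a sublevel set defined by their measurable frequencies. Here constant frequencies can resonate exactly, so we smooth in the scale $r$ rather than in the functions. For more than three points, nilsequences replace plane waves. The replacement of functions by dual functions follows Peluse and Prendiville.

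## 2. Stability suffices

**Proposition 3.** *A stable set has the density property.*

*Proof.* Assume that $a_0=0$ and that $A$ is Borel. Take cubes $Q_n$ with sides tending to infinity, in which the density of $A$ tends to a positive limit. Along a nonprincipal ultrafilter, set
$$\Phi(r)=\lim_n|Q_n|^{-1}\Lambda_r(1_{A\cap Q_n},1_A,\dots,1_A).$$
Split $Q_n$ into $O(|Q_n|r^{-d})$ cubes of side at most $r$, and rescale each by $r$. Stability gives
$$|\Phi(r')-\Phi(r)|\le\omega(\epsilon)\quad\text{for } r\le r'\le(1+\epsilon)r,\tag{1}$$
where $\omega(\epsilon)\to0$ as $\epsilon\to0$.

For uniformly random $(x,U)\in Q_n\times SO(d)$, consider the element $\mathbf n\mapsto1_A(x+U\sum_{j\ge1} n_ja_j)$ of $\{0,1\}^{\mathbb Z^{m-1}}$. The limiting law $\mu$ is invariant under the coordinate shifts $T_j$. Let $E$ be the event that the entry at $0$ is $1$. Then $\mu(E)>0$, and $\Phi(r)=\mu(E\cap\bigcap_jT_j^{-r}E)$ for $r\in\mathbb N$.

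For commuting measure-preserving transformations, the Cesàro means of such a sequence converge (Tao [T]), and their limit $L$ is positive (Furstenberg–Katznelson [FK]). Hence the mean of $\Phi$ over the integers in $[r,(1+\epsilon)r]$ tends to $L$. By (1), $\Phi(r)\to L>0$ as $r\to\infty$ through real values. ∎

## 3. Triangles: proof of Theorem 2

### 3.1. Conventions

Identify $\mathbb R^2$ with $\mathbb C$, so that $\xi\cdot z=\operatorname{Re}(\xi\bar z)$. Label the vertices so that the angles at $a_0$ and $a_1$ are acute. For real $N\ge1$ put
$$K=N(1_{[1,1+1/N]}-1_{[1+1/N,1+2/N]}),\qquad D_N=\int K(r)\Lambda_r\,dr.$$
It suffices to prove $|D_N(f)|\lesssim N^{-c}$. Indeed, after rescaling, the means of $\Lambda_r$ over adjacent intervals of length $l$ then differ by $O(l^c)$. By dyadic summation, $\Lambda_r$ differs by $O(l^c)$ from its mean over $[r,r+l]$, and Theorem 2 follows.

Suppose the bound fails. Then $|D_N(f)|\ge\eta$ along a sequence $N\to\infty$, where $\eta=N^{-o(1)}$ and $\eta\to0$. Choose $\kappa=N^{-o(1)}$ eventually smaller than every fixed power of $\eta$.

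Write $\tilde O(Y)$ for a quantity bounded by $N^{o(1)}Y$. A set is *large* if its relative measure is at least $N^{-o(1)}$. There are finitely many steps below, each with polynomial losses, so these bounds are uniform over the squares and parameters considered.

A *configuration* is a pair $g=(z,\theta)$, with $z$ in a fixed ball. Its vertices are $z_j=z+a_je^{i\theta}$. Put
$$b_{jk}=i(a_j-a_k)e^{i\theta},$$
the velocity of vertex $j$ under rotation about vertex $k$. If $x=x_Q+sb_{01}+tb_{02}$ and $w=e^{i\theta}(r+i(s+t))$, then
$$\begin{aligned}x+(a_1-a_0)w&=x_Q+(a_1-a_0)re^{i\theta}+tb_{12},\\ x+(a_2-a_0)w&=x_Q+(a_2-a_0)re^{i\theta}+sb_{21}.\end{aligned}\tag{2}$$
We use (2) with $x_Q$ the centre of a small square $Q$ containing $x$. We also use two standard facts.

**(A)** If a polynomial or trigonometric polynomial of bounded degree is $\tilde O(\gamma)$ on a large subset of a unit cube or circle, then its coefficients are $\tilde O(\gamma)$. This is the Remez inequality.

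**(B)** Fix a large set $\mathcal E$ of configurations, an index $j$, and a small constant $c$. Call $x$ *popular* if the angles of the configurations in $\mathcal E$ with $z_j=x$ have measure at least $c|\mathcal E|$. The popular points form a large set. Restricting $z_j$ to any large set of popular points leaves a large subset of $\mathcal E$.

### 3.2. Reduction to a sublevel set

**Lemma 4.** *If $f,A_\theta,B_\theta$ are bounded by $1$ and $f$ is supported in $[-\frac12,\frac12]^2$, then*
$$\int\Big|\iint f(sb_{01}+tb_{02})A_\theta(t)B_\theta(s)\,ds\,dt\Big|\,d\theta\lesssim\|\hat f\|_\infty^c.$$

*Proof.* Let $I$ be the left side, and put $F_y(p)=f(y+p/2)f(y-p/2)$. Two applications of Cauchy–Schwarz give
$$I^4\lesssim\int F_y(sb_{01}+tb_{02})\overline{F_y(sb_{01}-tb_{02})}\,ds\,dt\,d\theta\,dy.$$
The ratio $\mu=b_{02}/b_{01}$ is constant, and is neither real nor purely imaginary. Substitute $t=\tau s$ and $p=sb_{01}(1+\tau\mu)$. The integral becomes a constant times $\int\langle F_y,TF_y\rangle\,dy$, where
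$$TF(p)=\int_{\mathcal C}F(\lambda p)\,|d\lambda|,\qquad \mathcal C=\Big\{\frac{1-\tau\mu}{1+\tau\mu}:\tau\in\mathbb R\cup\{\infty\}\Big\}.$$
The circle $\mathcal C$ passes through $\pm1$ and is not centred at $0$. So $\log|\lambda|$ and $\arg\lambda$ are analytic along $\mathcal C$ and linearly independent modulo constants.

For $\zeta=(\sigma,n)\in\mathbb R\times\mathbb Z$, consider the Mellin transform $\tilde F(\zeta)=\int F(p)|p|^{-1-i\sigma}e^{-in\arg p}\,dp$. It diagonalises $T$, and van der Corput's lemma bounds the multiplier by $O(|\zeta|^{-c})$. Thus for $L\ge1$,
$$I^4\lesssim L^{-c}+\int_{|\zeta|\le L}\int|\tilde F_y(\zeta)|^2\,dy\,d\zeta.$$
Remove the region $|p|\lesssim L^{-2}$ smoothly, which changes $\tilde F_y$ by $O(L^{-2})$. On the support of $F_y$, the remaining weight is a Fourier integral of total mass $O(L^C)$.

For every $\xi$, the function $y\mapsto\widehat{F_y}(\xi)$ is a rescaled convolution of two modulations of $f$. Hence $\int|\widehat{F_y}(\xi)|^2dy\lesssim\|\hat f\|_\infty^2$. We obtain $I^4\lesssim L^{-c}+L^{C'}\|\hat f\|_\infty^2$, and optimise in $L$. ∎

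Let $\delta=\kappa N^{-1/2}$ and tile the plane by $\delta$-squares $Q$. In $D_N$ we may replace $re^{i\theta}$ by $e^{i\theta}(r+i\tau)$ with error $O(\kappa)$, provided $|\tau|,|\partial_\theta\tau|\lesssim\delta$. Indeed, this substitution has Jacobian $1+O(\delta)$ and moves $r$ by $O(\delta^2)$. So (2), Lemma 4 and Hölder's inequality give
$$|D_N(f)|\lesssim\kappa+\Big(\sum_Q\sup_\xi\Big|\int_Qf_0(x)e(\xi\cdot x)\,dx\Big|\Big)^c.\tag{3}$$
The same holds for $f_1$.

Write $D_N(f)=\int f_0G$. The dual function $G$ is bounded, has bounded support, and satisfies $D_N(\bar G,f_1,f_2)=\|G\|_2^2\gtrsim\eta^2$. Apply (3) to $\bar G$. It shows that we may replace $f_0$ by a function $\phi_0$ of the form $c_Qe(\xi_Q\cdot x)$ on each $Q$, with $|c_Q|\le1$, while keeping $|D_N|\gtrsim\eta^C$. Replace $f_1$ by $\phi_1$ in the same way.

Now let $G$ be the dual function for $f_2$. It is an integral, of total mass $2$, of products of translates of $\phi_0$ and $\phi_1$. Each product is a plane wave on each of at most nine rectangles partitioning $Q$. Hence $G$ has correlation at least $\frac1{18}\int_Q|G|^2$ with a plane wave on one rectangle in $Q$. We may therefore replace $f_2$ by a sum $\phi_2$ of such waves, one for each $Q$.

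Let $\xi_j(x)$ be the frequency of $\phi_j$ on the square containing $x$. Evaluating $\xi_j$ at $z_j$, define
$$F=\sum_j\xi_j,\qquad M=\sum_j\xi_j\cdot ia_je^{i\theta},\qquad v=\sum_j\xi_j\cdot a_je^{i\theta}.$$
Thus
$$\sum_j\bar a_j\xi_j=(v+iM)e^{i\theta}.\tag{4}$$

Replace $(z,re^{i\theta})$ by $(z+y,e^{i\theta}(r+i\tau))$, and average over $(y,\tau)\in[0,\kappa\delta]^3$. Outside a set of configurations of measure $O(\kappa)$, no vertex crosses a side of a square or rectangle. The integrand is then
$$e\big(F\cdot y+M\tau+v(r-1)\big)\prod_j\phi_j(z_j).$$
Since $\int K=0$, integration gives
$$\eta^C\lesssim\kappa+\int\frac{\min(|v|/N,\,N/|v|)}{1+\kappa\delta(|F|+|M|)}\,dg.$$
Divide every $\xi_j$ by $N$. On a large set we now have
$$F,M=\tilde O(N^{-1/2}),\qquad N^{-o(1)}\le|v|\le N^{o(1)}.\tag{5}$$

We may also assume $\xi_j=\tilde O(1)$. To see this, note that the solutions of $\sum c_j=\sum\bar a_jc_j=0$ are the multiples of one vector $(c_j)$ with nonzero entries. By (4) and (5), the three numbers $\xi_j(z_j)/c_j$ lie within some $L=N^{o(1)}$ of each other. For a suitably shifted grid of mesh $10L$, they share a cell for at least half of the configurations. Subtract from $\xi_j(x)$ the product of $c_j$ and the centre of the cell containing $\xi_j(x)/c_j$. This preserves $F,M,v$ on those configurations.

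For $\epsilon$ a fixed negative power of $N$, call $(\xi_j)$ an *$\epsilon$-equilibrium on $\mathcal E$* if:

- each $\xi_j$ is $\tilde O(1)$ and constant on the squares of a grid of mesh at least $N^{-o(1)}\epsilon$;
- $F,M=\tilde O(\epsilon)$ on $\mathcal E$.

The following sublevel set estimate contradicts (5), and so proves Theorem 2.

**Proposition 5.** *For an $\epsilon$-equilibrium on a large set, $v=\tilde O(\epsilon^{1/4})$ on a large subset.*

### 3.3. Equilibria can be differentiated

**Lemma 6.** *Let $S\subset[-\frac12,\frac12]^2$ be large, and let $u:S\to\mathbb C$ be measurable. Let $S_\theta\subset S$ be a measurable family such that each $x\in S$ lies in $S_\theta$ for a large set of $\theta$. Suppose that, for $x=sb_{01}+tb_{02}\in S_\theta$,*
$$u\cdot b_{02}=V_\theta s+A_\theta(t)+\tilde O(\gamma),\qquad u\cdot b_{01}=V_\theta t+B_\theta(s)+\tilde O(\gamma).$$
*Then $u$ is within $\tilde O(\gamma)$ of a real-affine map on a large subset of $S$. If all $V_\theta=0$, this map can be taken constant.*

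*Proof.* First suppose $V_\theta=0$. Let $S'\subset S$ be any large set. Apply Cauchy–Schwarz along lines parallel to $b_{01}$, and pass to polar coordinates in $x-y$. This gives a large set of pairs $x,y\in S'$ with
$$(u(x)-u(y))\cdot\mu(x-y)=\tilde O(\gamma).\tag{6}$$
Lines parallel to $b_{02}$ give another large set of pairs satisfying (6) with $\mu^{-1}$ in place of $\mu$.

By Hölder's inequality, there are $y_1,y_2,y_3$ spanning a triangle of area at least $N^{-o(1)}$, and a large set $X$ of points satisfying (6) with all three. Subtracting these relations shows that $u(x)\cdot\mu(y_1-y_i)$ is affine in $x$ up to $\tilde O(\gamma)$, for $i=2,3$. Thus $u(x)=Lx+c+\tilde O(\gamma)$ on $X$, with $L$ real-linear.

Insert this in (6) with $y=y_1$. By (A), the quadratic form $Lh\cdot\mu h$ has coefficients $\tilde O(\gamma)$. So $Lh=i\beta\mu h+\tilde O(\gamma|h|)$ for some real $\beta$. The relation with $\mu^{-1}$, for a pair in $X$ at distance at least $N^{-o(1)}$, gives $\beta\sin(2\arg\mu)=\tilde O(\gamma)$. Hence $L=\tilde O(\gamma)$.

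For general $V_\theta$, consider homotheties $hx=\lambda x+b$ with $1\le\lambda\le2$ and $|b|\le3$. On $S_\theta\cap h^{-1}S_\theta$, the map $u\circ h-\lambda u$ satisfies the displayed hypotheses with $V_\theta=0$. Also $\int|S_\theta\cap h^{-1}S_\theta|\,db=|S_\theta|^2$. So, after discarding points lying in too few of these sets, the first case applies for a large set of $h$. Thus for a large set of $(x,y,h)$, all four points $x,y,hx,hy$ lie in $S$ and
$$u(hy)-u(hx)=\lambda(u(y)-u(x))+\tilde O(\gamma).$$

Fix a suitable $x$, and put $w=y-x$ and $\ell_w=u(y)-u(x)$. By Fubini, we may restrict $hx$ to one line perpendicular to $w$. For a large set of $w$, the points $hy=hx+\lambda w$ then form a large set $X_w\subset S$ such that
$$u(p)-u(p')=\tau\ell_w+\tilde O(\gamma)\quad\text{whenever }p,p'\in X_w,\ p-p'=\tau w.$$
Take sufficiently many such vectors, with lengths and mutual angles at least $N^{-o(1)}$. By Cauchy–Schwarz, $X=X_w\cap X_{w'}$ is large for two of them.

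Define $L$ by $Lw=\ell_w$ and $Lw'=\ell_{w'}$. On $X$, the map $u-L$ is constant up to $\tilde O(\gamma)$ along every line parallel to $w$ or $w'$. Discard the $w$-lines that meet $X$ in too small a set, and choose a $w'$-line meeting the remainder in a large set. The $w$-lines through this intersection cover a large part of $X$, on which $u-L$ is constant up to $\tilde O(\gamma)$. ∎

**Lemma 7.** *Let $\xi$ be an $\epsilon$-equilibrium on a large set $\mathcal E$, and let $\rho=\epsilon^{1/2}$. There are maps $\ell_j$, affine on each square of the $\rho$-grid with coefficients $\tilde O(1)$, such that $\xi_j(z_j)=\ell_j(z_j)+\tilde O(\epsilon)$ for all $j$ on a large subset of $\mathcal E$.*

*Proof.* Let $\rho_0=\rho/n$, with $n=N^{o(1)}$ an integer. It suffices to work with $\rho_0$-squares, since we can afterwards pigeonhole their positions inside the $\rho$-squares. Delete the configurations having a vertex within $C\rho_0^2$ of a grid line of $\xi$. For suitable $n$ this removes at most half of $\mathcal E$.

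For $x=x_Q+sb_{01}(\theta)+tb_{02}(\theta)$ in a $\rho_0$-square $Q$, consider the configuration with $z_0=x$ and angle $\theta+s+t$. This change of angle has Jacobian $1+O(\rho_0)$, so we can use $(x,\theta)$ as coordinates. By (2) and the deletion, on $\mathcal E$ the value $\xi_1(z_1)$ depends only on $(Q,\theta,t)$, and $\xi_2(z_2)$ only on $(Q,\theta,s)$. By (4), with $b_{jk}=b_{jk}(\theta)$,
$$\begin{aligned}\xi_0\cdot b_{02}+\xi_1\cdot b_{12}&=v\,(s+t)+\tilde O(\epsilon),\\ \xi_0\cdot b_{01}+\xi_2\cdot b_{21}&=v\,(s+t)+\tilde O(\epsilon).\end{aligned}\tag{7}$$

The right sides are $\tilde O(\rho)$. In each square where the popular points form a large set, rescale and apply Lemma 6 with $V_\theta=0$ and $\gamma=\rho$. By (B), we may shrink $\mathcal E$ so that $\xi_0(z_0)$ is determined up to $\tilde O(\rho)$ by the square containing $z_0$. Do the same at vertex $1$.

Since $F=\tilde O(\epsilon)$, the value $v$ is now determined up to $\tilde O(\rho)$ by $(Q,\theta)$ and the square containing $z_1$. Given $(Q,\theta)$, there are $O(1)$ such squares, and we keep the most frequent. Then $v=V_{Q,\theta}+\tilde O(\rho)$, so (7) holds with $V_{Q,\theta}$ in place of $v$.

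Lemma 6 with $\gamma=\epsilon$ now gives $\ell_0$. Its gradient is $\tilde O(1)$ by (A), because it is within $\tilde O(\rho)$ of a constant on a large part of $Q$. Obtain $\ell_1$ likewise, and set both to zero on unused squares.

Finally, $\xi_2(z_2)=-\ell_0(z_0)-\ell_1(z_1)+\tilde O(\epsilon)$. For a fixed angle, the right side is given on each square by $O(1)$ affine functions of $z_2$. Where the points popular for vertex $2$ form a large set, one angle and one of these functions serve a large part of them. This defines $\ell_2$, and (B) finishes the proof. ∎

Lemma 7 lets us differentiate approximate identities. Suppose $\Psi(g)$ is linear in the values of such maps $\ell_j(z_j)$, with coefficients smooth in $\theta$, and $\Psi=\tilde O(\rho^2)$ on a large set. Split the configurations into $\rho$-cubes, and further by the squares containing their vertices. Discard the pieces in which the set is too small. On each remaining piece, $\Psi$ agrees with a function whose second derivatives are $\tilde O(1)$. Taylor's formula and (A) give $\nabla\Psi=\tilde O(\rho)$ there.

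### 3.4. Proof of Proposition 5

We pass to large subsets without further comment. Let $X_k$ be the vector field of rotation about vertex $k$. Thus $X_k\theta=1$ and $X_kz_j=b_{jk}$, and each $b$ has derivative $ib$. For $\{j,k,l\}=\{0,1,2\}$,
$$\xi_j\cdot b_{jl}+\xi_k\cdot b_{kl}=\tilde O(\epsilon),\qquad v=-\xi_j\cdot ib_{jl}-\xi_k\cdot ib_{kl}+\tilde O(\epsilon).\tag{8}$$

**First differentiation.** Let $H_j$ be the derivative of $\ell_j$, a real $2\times2$ matrix. Applying $X_k$ to the first relation in (8) gives
$$H_jb_{jk}\cdot b_{jl}=v+\tilde O(\rho).\tag{9}$$
Exchanging $k$ and $l$ shows that $H_j$ is symmetric up to $\tilde O(\rho)$. Differentiating $F$ and $M$ in $z$ shows that $(H_jy)_j$ is a $\rho$-equilibrium for $y=1$ and $y=i$. In particular, for bounded $y$,
$$\sum_jH_j=\tilde O(\rho),\qquad H_jy\cdot b_{jl}+H_ky\cdot b_{kl}=\tilde O(\rho).\tag{10}$$

**Second differentiation.** The values of $\ell_j$ at the centres of the squares form a third $\rho$-equilibrium, within $\tilde O(\rho)$ of $\xi$. Apply Lemma 7 to these three equilibria in turn. We may then differentiate (8) and (9) at scale $\rho^{1/2}$. Let $H_j'$ be the resulting derivative of $\xi_j$, and $T_j(y)$ the derivative of $H_j$ in direction $y$. Write $\approx$ for equality up to $\tilde O(\rho^{1/2})$.

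First we show $H_j'\approx H_j$. Both families satisfy (9) and (10) to this accuracy. A symmetric matrix has the form $Eh=\beta h+\alpha\bar h$ with $\beta\in\mathbb R$, and
$$Eb_{01}\cdot b_{02}=\beta\,b_{01}\cdot b_{02}+\operatorname{Re}(\bar\alpha b_{01}b_{02}).\tag{11}$$
Here $b_{01}\cdot b_{02}$ is a nonzero constant, and the last term has frequencies $\pm2$ in $\theta$. So (A) and (B) give $H_0'\approx H_0$. Likewise $H_1'\approx H_1$, and then $H_2'\approx H_2$ by (10).

Let $v_j$ be the left side of (9), and let $\dot v_j$ be its $\theta$-derivative with $H_j$ held fixed. Put $p_{jk}=H_j(ib_{jk})\cdot b_{jl}$. Symmetry gives $\dot v_j\approx p_{jk}+p_{jl}$, and (10) gives $p_{jk}\approx p_{kj}$.

Apply $X_0$ to $v_0=-\xi_1\cdot ib_{10}-\xi_2\cdot ib_{20}+\tilde O(\rho)$. By (8), symmetry and (10),
$$\dot v_0\approx-H_1(ib_{10})\cdot b_{10}-H_2(ib_{20})\cdot b_{20}\approx-H_1(ib_{12})\cdot b_{10}=-p_{12}.$$
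Thus $p_{01}+p_{02}+p_{12}\approx0$, and so $\dot v_0+\dot v_1+\dot v_2\approx0$.

For $k=1,2$, apply $X_k$ to $v_0=v_k+\tilde O(\rho)$. This gives $T_0(b_{0k})b_{01}\cdot b_{02}+\dot v_0\approx\dot v_k$. Adding the two relations,
$$T_0(b_{01}+b_{02})b_{01}\cdot b_{02}+3\dot v_0\approx0.$$
For fixed $z_0$, the first term has only odd frequencies in $\theta$, while the second has frequencies $\pm2$. By (A), (B) and (11), $H_0\approx\beta_0I$ for a real $\beta_0$. Similarly $H_1\approx\beta_1I$.

Now (10) gives $\beta_0b_{02}+\beta_1b_{12}\approx0$. These two vectors are independent, so $\beta_0\approx0$. By (9), $v\approx0$. This proves Proposition 5 and Theorem 2. ∎

## 4. Control by Gowers norms

Put $\Delta_hf(x)=f(x+h)\overline{f(x)}$. For a tuple $\mathbf V=(V_1,\dots,V_s)$ of nonzero subspaces, let
$$[f]_{\mathbf V}=\int_{V_1\times\dots\times V_s}\int_{\mathbb R^d}\Delta_{h_1}\cdots\Delta_{h_s}f\,dx\,dh\ \ge0.$$
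This is symmetric in the subspaces. We have $[f]_{\mathbf V,\mathbf W}=\int_{\mathbf W}[\Delta_hf]_{\mathbf V}\,dh$, and $[f]_{\mathbf V}^2\lesssim[f]_{\mathbb R^d,\mathbf V}$ on $\mathcal F_R$. Taking $q$ copies of $\mathbb R^d$ defines the Gowers norm $\|f\|_{U^q}^{2^q}$.

Call $P$ *controlled*, with order $q$, if $\Lambda_1(f_n)\to0$ whenever all $f_{j,n}$ lie in one class $\mathcal F_R$ and $\|f_{j,n}\|_{U^q}\to0$ for some $j$.

The next lemma is a continuous version of the concatenation theorems of Tao–Ziegler [TZ]. The Cauchy–Schwarz approach follows Kuca and Kravitz–Kuca–Leng [KKL].

**Lemma 8.** *There is $q=q(s,d)$ such that, if $f_n\in\mathcal F_R$ and $\|f_n\|_{U^q}\to0$, then $\int[f_n]_{UV_1,\dots,UV_s}\,dU\to0$.*

*Proof.* Call a random tuple $\mathbf V$ *good* if, for some $q$, the hypothesis implies $\mathbb E[f_n]_{\mathbf V}\to0$. Equivalently, $\mathbb E[f]_{\mathbf V}\le\epsilon+C_{\epsilon,R}\|f\|_{U^q}^{2^q}$ on $\mathcal F_R$ for every $\epsilon>0$. Applying this to derivatives of $f$ shows that joining independent good tuples gives a good tuple.

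Let $(\mathbf W,V)$ be random, with $\mathbf W$ nonempty, and let $(\mathbf W',V')$ be an independent copy. We claim that $(\mathbf W,V)$ is good if $(\mathbf W,\mathbf W',V+V')$ is.

Use Cauchy–Schwarz in $x$ to remove the factor $f(x)$ from $\mathbb E[f]_{\mathbf W,V}$. What remains is the expected integral of a product of values of $f$ or $\bar f$ at
$$x+\omega\cdot h\ \ (\omega\ne0),\qquad x+v+\omega\cdot h,$$
and at the corresponding primed points, where $\omega$ ranges over $0$–$1$ vectors. All variables are bounded on the support of this product.

Replace $x$ by $x-\sum h_i-\sum h_i'$. Apart from the two factors originally at $x+v$ and $x+v'$, each factor is now independent of some $h_i$ or $h_i'$. Cauchy–Schwarz in each of these variables bounds a fixed power of the integral by a constant times
$$\int_{|v|,|v'|\le C}[\Delta_{v-v'}f]_{\mathbf W,\mathbf W'}\,dv\,dv'\le C(V,V')\,[f]_{\mathbf W,\mathbf W',V+V'}.$$
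Here the positive definite weights $1_B*1_B$ produced by cutting off to balls have been dropped one at a time, by positivity. For $f=f_n$, the left side is bounded and tends to zero in probability. This proves the claim.

Suppose that $\mathbf W$ is good and that $V$ has a rotation-invariant law. Apply the claim $d$ times. A sum of $2^d$ independent copies of $V$ is almost surely $\mathbb R^d$, so $(\mathbf W,V)$ is good. Starting from $\mathbf W=(\mathbb R^d)$, we find that $(\mathbb R^d,UV_1,\dots,UV_s)$ is good. The lemma follows. ∎

**Proposition 9.** *A set of $m$ points in $\mathbb R^d$ of affine dimension $k$ is controlled, with order depending only on $m$ and $d$, in each of these cases:*

*(i) $m\le d$;*

*(ii) $d>\max(k,m-k)$;*

*(iii) it is a simplex and $k=d\ge2$.*

*Proof.* By symmetry, suppose that the norm of $f_0=f_{0,n}$ tends to zero. The case $m=1$ is trivial. For $m\ge2$, case (i) is contained in (ii), which we prove by induction on $d$.

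Choose an affine basis from $P$ containing $a_0$. Translate so that its other $k$ points affinely span a linear subspace $L$. Write $a_j=a_j'+t_ju$, with $a_j'\in L$ and $u\in L^\perp$ a unit vector. The set $J=\{j:t_j\ne0\}$ contains $0$, and $|J|\le m-k\le d-1$. Also $\dim L^\perp\ge2$.

Rotations of $L^\perp$ fix the points with $j\notin J$. Averaging over these rotations and applying Cauchy–Schwarz gives
$$|\Lambda_1(f)|^2\lesssim\mathbb E_{u'}\iint\prod_{j\in J}f_j\big(x+U(a_j'+t_ju)\big)\overline{f_j\big(x+U(a_j'+t_ju')\big)}\,dx\,dU,$$
where $u'$ is a uniformly random unit vector in $L^\perp$. Put
$$\nu=\tfrac12(u-u'),\qquad c_j=a_j'+\tfrac12t_j(u+u'),\qquad\phi_j(x)=f_j(x+t_jU\nu)\overline{f_j(x-t_jU\nu)}.$$
The integrand is $\prod_j\phi_j(x+Uc_j)$. Almost surely, the $c_j$ are distinct points of the hyperplane $\nu^\perp$.

Average also over rotations of $\nu^\perp$, which do not change $\phi_j$. The right side becomes an integral, over $u'$, $U$ and hyperplanes $\Pi\perp U\nu$, of the $(d-1)$-dimensional form for $\{c_j\}$ applied to the functions $\phi_j|_\Pi$. By induction this form is controlled, with some fixed order $q$. Moreover,
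$$\int\|\phi_0|_\Pi\|_{U^q}^{2^q}\,d\Pi=[\Delta_{2t_0U\nu}f_0]_{(U\nu)^\perp,\dots,(U\nu)^\perp}.$$

The vector $U\nu$ has uniform direction and an independent, absolutely continuous length. Apply Lemma 8 to a line together with $q$ copies of its orthogonal complement. It shows that the last quantity tends to zero in probability. Along a subsequence of any given subsequence, the norms therefore tend to zero for almost every $(u',U,\Pi)$. Dominated convergence proves (ii).

For (iii), first take $d=2$. By Theorem 2, $\Lambda_1$ is a uniform limit of forms $\iint\prod_jf_j(z+a_jw)\beta(w)\,dz\,dw$ with $\beta\in C_c^\infty(\mathbb C)$. Expand $\beta$ as a Fourier integral and absorb the characters into $f_1$ and $f_2$. By Plancherel's theorem, each such form is $O_\beta(\|\hat f_0\|_\infty)=O_\beta(\|f_0\|_{U^2})$. So triangles are controlled with order $2$.

For general $d$, let $V$ be the plane perpendicular to the face spanned by $a_2,\dots,a_d$. The projection of $P$ to $V$ is a triangle. Averaging over rotations of $V$ expresses $\Lambda_1$ as an integral of forms for this triangle. Their first arguments are the restrictions of $f_0$ to planes parallel to $UV$. Apply Lemma 8 to $(V,V)$ and conclude as before. ∎

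## 5. Controlled spherical sets are stable

All nilpotent Lie groups here are connected and simply connected. A lattice gives the Lie algebra a rational structure. We use the standard facts of Mal'cev theory [R, Ch. II]. A *character* of a Lie algebra is a Lie algebra homomorphism to $\mathbb R$.

A *nilsequence* will mean a sequence of functions $\psi_n(x)=F(g_n(x)\Gamma)$ on $\mathbb R^d$. The nilmanifold $G/\Gamma$ and the continuous function $F$ are fixed, and the maps $\log g_n$ are polynomials of bounded degree.

We use the inverse theorem of Green, Tao and Ziegler [GTZ] in the following form. Given $q\ge2$ and $\eta>0$, there are constants $c,C>0$ and finitely many nilmanifolds with this property. If $|u|\le1$ is supported on an interval $I\subset\mathbb Z$ and
$$\sum_{n,h}\Delta_{h_1}\cdots\Delta_{h_q}u(n)\ge\eta|I|^{q+1},$$
then $|\sum_nu(n)F(a^nb\Gamma)|\ge c|I|$ for one of these nilmanifolds, some $a,b\in G$, and some $F$ of Lipschitz norm at most $C$.

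**Lemma 10.** *If $f_n\in\mathcal F_R$ and $\|f_n\|_{U^q}\gtrsim1$, then along a subsequence $|\int f_n\psi_n|\gtrsim1$ for some nilsequence $\psi_n$.*

*Proof.* Approximating in $L^1$, assume that $f_n(x)=u_n(\mathbf k)$ for $Mx\in\mathbf k+[-\frac12,\frac12)^d$, where $M=M_n\to\infty$. Then $M^{d(q+1)}\|f_n\|_{U^q}^{2^q}$ is an average of Gowers inner products of translates of $u_n$. By the Gowers–Cauchy–Schwarz inequality,
$$\sum_{\mathbf k,h}\Delta_{h_1}\cdots\Delta_{h_q}u_n(\mathbf k)\gtrsim M^{d(q+1)}.$$

Let $K$ be a large constant multiple of $M$. The map $\lambda(y)=\sum_iK^{i-1}y_i$ is a Freiman isomorphism of order two on the support of $u_n$, so it preserves this sum. The inverse theorem and Arzelà–Ascoli give, along a subsequence,
$$\Big|\sum_{\mathbf k}u_n(\mathbf k)F(p_n(\mathbf k)\Gamma)\Big|\gtrsim M^d,\qquad p_n(y)=a_n^{\lambda(y)}b_n,$$
with $F$ and $G/\Gamma$ fixed.

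We pass to real arguments by a variant of the lifting in [GTZ, Appendix C]. Let $(\mathfrak g_i)$ be the lower central series. Let $\mathcal P$ be the group, under pointwise multiplication, of maps $y\mapsto\exp\sum_\alpha y^\alpha X_\alpha$ with $X_\alpha\in\mathfrak g_{\max(1,|\alpha|)}$. Form $\tilde G=\mathcal P\rtimes\mathbb R^d$, with $\tau_yp\tau_y^{-1}=p(\cdot+y)$. This group is nilpotent: give $y^\alpha\mathfrak g_i$ weight $2i-|\alpha|$ and translations weight $1$.

Let $\tilde\Gamma$ consist of the $\tau_{\mathbf k}p$ with $\mathbf k\in\mathbb Z^d$ and $p(\mathbb Z^d)\subset\Gamma$. This subgroup is discrete and its logarithms span the Lie algebra, so it is a lattice.

Take a continuous $\beta$ of integral $1$ supported in $(-\frac12,\frac12)^d$. The function
$$\tilde F(\tau_yp)=\sum_{\mathbf k}\beta(y-\mathbf k)F(p(\mathbf k)\Gamma)$$
is continuous and right $\tilde\Gamma$-invariant. The nilsequence $\psi_n(x)=\tilde F(\tau_{Mx}p_n)$ has the required correlation. ∎

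From now on, limits are taken along a nonprincipal ultrafilter. Let $Z=\mathbb R^d\times SO(d)$. The next proof uses the familiar principle that limits of expanding curves acquire invariance; compare [KSS].

**Lemma 11.** *Let $H/\Gamma$ be a nilmanifold, and let $\mathcal A$ be a finite-dimensional space of real-analytic functions on $Z$ containing the constants. Let $Y_n\in\mathcal A\otimes\mathfrak h$. Suppose that $\ell\circ Y_n\to\infty$ in $\mathcal A/\mathbb R$ for every nonzero rational character $\ell$ of $\mathfrak h$. Then, for $\phi\in C_c(Z\times H/\Gamma)$,*
$$\int_Z\phi\big(z,\exp(Y_n(z))\Gamma\big)\,dz\to\int_Z\int_{H/\Gamma}\phi(z,y)\,dy\,dz.$$

*Proof.* Write the limit measure as $dz\,d\nu_z$. We induct on $\dim H$, the case of dimension zero being trivial. By induction, for almost every $z$, the projection of $\nu_z$ modulo each nontrivial connected rational normal subgroup is Haar measure.

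Put $h_n=\exp Y_n$. The forms $\omega_n=dh_n\,h_n^{-1}$ lie in a fixed finite-dimensional space of analytic $\mathfrak h$-valued forms. Since $\ell\circ\omega_n=d(\ell\circ Y_n)$, their norms tend to infinity. Let $\omega\neq0$ be the limit of $\omega_n/\|\omega_n\|$. Choose an invariant vector field $X$ on $Z$ with $v=\omega(X)\not\equiv0$. By analyticity, $v(z)\ne0$ almost everywhere.

For smooth $\phi$, divide the identity $\int X[\phi(z,h_n(z)\Gamma)]\,dz=0$ by $\|\omega_n\|$ and take the limit. It follows that $\nu_z$ is invariant under $\exp(\mathbb Rv(z))$ for almost every $z$.

Fix such a $z$. Let $\mathfrak n$ be the smallest rational ideal containing $v=v(z)$, and let $N=\exp\mathfrak n$. For each nonzero rational character $\ell$ of $\mathfrak n$, the polynomial $h\mapsto\ell(\mathrm{Ad}(h^{-1})v)$ is nonzero. Otherwise $v$ would lie in the smaller rational ideal
$$\{w\in\mathfrak n:\ell(\mathrm{Ad}(h)w)=0\text{ for all }h\in H\}.$$
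The union of the zero sets of these polynomials is Haar null. It is invariant under the centre of $H$ and under right multiplication by $\Gamma$. Since $\nu_z$ projects to Haar measure modulo the centre, this union is also $\nu_z$-null.

Green's theorem [AGH] says that a nilflow is uniquely ergodic if no nonzero rational character annihilates its generator. So, for $\nu_z$-almost every $h\Gamma$, the orbit
$$\exp(tv)h\Gamma=h\exp(t\,\mathrm{Ad}(h^{-1})v)\Gamma$$
equidistributes in $Nh\Gamma$. Hence $\nu_z$ is $N$-invariant. Its projection modulo $N$ is Haar measure, so $\nu_z$ is Haar measure. ∎

The next lemma is where sphericity enters.

**Lemma 12.** *Let $d\ge2$ and $|a_j|=1$ for all $j$. Let $\Phi(x,r,U)=\sum_jp_j(x+rUa_j)$, with polynomials $p_j$. If $\Phi$ is constant on $\{r=1\}$, then it is constant.*

*Proof.* Subtract the constant, and suppose $\Phi\ne0$. Applying the Laplacian $\nabla_x^2$ preserves the form of $\Phi$ and its vanishing at $r=1$. Passing to the last nonzero iterate, we may assume $\nabla_x^2\Phi=0$.

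Let $\mathcal L$ be the Casimir operator on $SO(d)$, normalised to act on functions of $Ua_j$ as the spherical Laplacian. Since all $|a_j|=1$, the polar form of the Laplacian gives
$$0=r^2\nabla_x^2\Phi=\big(r^2\partial_r^2+(d-1)r\partial_r+\mathcal L\big)\Phi.$$
Write $\Phi=\sum_lr^l\Phi_l$. Then $\mathcal L\Phi_l=-l(l+d-2)\Phi_l$. These eigenvalues are distinct and $\sum_l\Phi_l=0$. So every $\Phi_l$ vanishes, a contradiction. ∎

**Proposition 13.** *For $d\ge2$, a controlled spherical set is stable.*

*Proof.* Normalise so that $|a_j|=1$. Suppose that $r_n\to1$ and that $D_n=\Lambda_{r_n}-\Lambda_1$ satisfies $|D_n(f_n)|\gtrsim1$.

*Reduction to nilsequences.* Write $D_n(f_n)=\int f_{0,n}G_n$. The functions $G_n$ are uniformly bounded, with uniformly bounded supports, and
$$D_n(\bar G_n,f_{1,n},\dots)=\|G_n\|_2^2\gtrsim1.$$
By rescaling, control applies to $\Lambda_{r_n}$ as well as to $\Lambda_1$. So $\|G_n\|_{U^q}\gtrsim1$.

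By Lemma 10, we may replace $f_{0,n}$ by a nilsequence times a fixed continuous cutoff, while keeping $|D_n|\gtrsim1$. Repeating this in each argument, and relabelling subsequences, we may assume
$$f_{j,n}(x)=\chi_j(x)F_j(g_{j,n}(x)\Gamma_j).$$
Multiplying on the right by elements of $\Gamma_j$, we may also assume that $g_{j,n}(0)$ is bounded.

*Factorisation.* Let $\mathcal O\subset\mathbb R^{\mathbb N}$ be the space of sequences with finite ultralimit, and choose a linear complement $\mathcal I$. Every nonzero element of $\mathcal I$ tends to infinity in absolute value. We claim that
$$g_{j,n}=\varepsilon_{j,n}\exp Y_{j,n},$$
where $\varepsilon_{j,n}$ converges locally uniformly to some $\varepsilon_j$, and the $Y_{j,n}$ are polynomials of bounded degree whose coefficient sequences lie in $\mathcal I$.

Start with $\varepsilon=1$ and $Y=\log g$. Let $B$ be the $\mathcal O$-part of $Y$, taken coefficientwise, and suppose that it takes values in the $i$-th term $\mathfrak g_i$ of the lower central series. Then
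$$\log(\exp(-B)\exp Y)\equiv Y-B\pmod{\mathfrak g_{i+1}}.$$
Absorbing $\exp B$ into $\varepsilon$ therefore moves the $\mathcal O$-part into $\mathfrak g_{i+1}$. This process terminates, which proves the claim. Also $Y_{j,n}(0)=0$, since its coordinates lie in $\mathcal O\cap\mathcal I$.

*Equidistribution.* In the product of the Lie algebras, put
$$\mathbf Y_n(x,r,U)=\big(Y_{j,n}(x+rUa_j)\big)_j.$$
Let $\mathfrak h$ be the smallest rational subalgebra containing all values of all $\mathbf Y_n$. Let $\ell$ be a nonzero rational character of $\mathfrak h$, extended linearly to the whole algebra.

The functions $\ell\circ\mathbf Y_n$ lie in the finite-dimensional space $\mathcal W$ of sums $\sum_jp_j(x+rUa_j)$ of bounded degree with $p_j(0)=0$. Their coordinate sequences lie in $\mathcal I$. By minimality of $\mathfrak h$, these sequences are not all zero. Thus $\ell\circ\mathbf Y_n\to\infty$ in $\mathcal W$.

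By Lemma 12, restriction to $r=1$ is injective from $\mathcal W$ to functions on $Z$ modulo constants. By finite dimensionality, restriction to nearby values of $r$ is uniformly bounded below. So Lemma 11 applies to both $\mathbf Y_n(\cdot,1,\cdot)$ and $\mathbf Y_n(\cdot,r_n,\cdot)$, on the same nilmanifold $X=H/(H\cap\prod_j\Gamma_j)$, where $H=\exp\mathfrak h$.

Therefore $\Lambda_1(f_n)$ and $\Lambda_{r_n}(f_n)$ have the same limit,
$$\int_Z\int_X\prod_j\chi_j(x+Ua_j)\,F_j\big(\varepsilon_j(x+Ua_j)y_j\big)\,dy\,dx\,dU.$$
This contradicts $|D_n(f_n)|\gtrsim1$. ∎

## 6. Proof of Theorem 1

In case (b), $P$ is controlled by Proposition 9(ii).

In case (a), Proposition 9(i) applies unless $m=d+1$. If $m=d+1$, then $k\ge2$, because a line meets a sphere in at most two points. Then Proposition 9(iii) applies if $k=d$, and 9(ii) applies if $k<d$.

So in cases (a) and (b), $P$ is stable by Proposition 13.

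In case (c), change the scale of one factor at a time. Let $P_i$ be a factor of dimension $k_i$, and let $V$ be the orthogonal complement of the other factors. Then $\dim V=k_i+d-k\ge2$, so $P_i$ is stable in $V$ by case (a). Averaging over $SO(V)$ writes the form for $P$ as an integral, over a bounded parameter set, of forms for $P_i$ with arguments in $\mathcal F_R$. Summing the changes over the factors shows that $P$ is stable.

Proposition 3 completes the proof. ∎

Together with Graham's necessity theorem [G], case (a) gives the characterisation stated in the abstract.
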